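\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\MinVol}{MinVol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Fl}{\mathrm{Fl}}
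\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Minimal entropy for uniform lattices in\\
$\mathrm{SO}(p,q)$, $\mathrm{SU}(p,q)$ and $\mathrm{Sp}(p,q)$ with $q$ large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In each rank, we prove the minimal entropy conjecture for the compact quotients of all but finitely many irreducible symmetric spaces of noncompact type. The locally symmetric metric is the only minimizer. The result extends to products and to maps of nonzero degree.
\end{abstract}

\section{Introduction}

The volume entropy of a closed Riemannian manifold $(Y,g)$ is the exponential growth rate of balls in its universal cover,
\[h(g)=\lim_{R\to\infty}\frac1R\log\Vol B(y,R).\]
Let $M=\Gamma\backslash X$ be a closed locally symmetric $n$-manifold of noncompact type, and let $X_1,\dots,X_k$ be the irreducible factors of $X$. Scale each $X_i$ so that its entropy is $\sqrt{\dim X_i}$, and call $g_0$ the resulting metric. Then $h(g_0)=\sqrt n$, and $g_0$ minimizes $h^n\Vol$ among all rescalings of the factors (compare \cite[\S2]{CF1}). The minimal entropy conjecture, which goes back to Gromov \cite{Gro} in the hyperbolic case, predicts a positive answer to the following question.

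\begin{quest}\label{question}
Does $g_0$ minimize $h(g)^n\Vol(M,g)$ among all Riemannian metrics on $M$?
\end{quest}

To our knowledge, the answer was not known for any irreducible $X$ of rank at least two. We obtain it whenever the dimension exceeds a fixed power of the rank. Closed manifolds are taken connected and oriented. For the inequality this costs nothing, as one can pass to a double cover.

\begin{thm}[Main theorem]\label{main}
There is an absolute constant $a$ with the following property. Suppose that
\[\dim X_i\ge(\rank X_i)^a\quad\text{for every } i,\]
and that at most one $X_i$ is the hyperbolic plane $\Hyp$. Then every metric $g$ on $M$ satisfies
\[h(g)^n\Vol(M,g)\ge h(g_0)^n\Vol(M,g_0).\]
If no $X_i$ is $\Hyp$, equality holds only if $(M,g)$ is homothetic to $(M,g_0)$.
\end{thm}

The dimension condition is empty in rank one. In rank $p\ge2$ it is satisfied by the symmetric spaces of $\mathrm{SO}(p,q)$, $\mathrm{SU}(p,q)$ and $\mathrm{Sp}(p,q)$ for $q\ge p^{a}$, and it leaves out only finitely many irreducible spaces. All these spaces have compact quotients \cite{Bor}. The lattice may be reducible or irreducible, and $g$ is arbitrary.

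Katok \cite{Kat} answered Question~\ref{question} for surfaces. Besson, Courtois and Gallot answered it within the conformal class of an irreducible $g_0$ \cite{BCG1}, and then for all metrics in rank one \cite{BCG2}. Their argument for the Cayley plane was completed by Ruan \cite{Ruan}. Connell and Farb \cite{CF1} treated products of rank one spaces of dimension at least three; see also \cite{BCG3}. For irreducible spaces of higher rank, with some exceptions in low dimension, they proved the inequality up to a multiplicative constant \cite{CF2}.

The starting point of this paper is Merlin's work \cite{Mer}, where the inequality is stated for quotients of $(\Hyp)^k$. We do not use that statement. Indeed, Remark~\ref{planes} shows that for $k=2$ the form constructed there is not a calibration, and this is why Theorem~\ref{main} allows only one plane. Our method does not settle the case of several planes, nor spaces such as $\mathrm{SL}_m(\R)/\mathrm{SO}(m)$. The constant $a$ is effective, but we have not computed it.

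The proof uses the calibration method of \cite{BCG2}, which is the subject of Section~\ref{method}. The Jacobian of the barycenter map is $\det H^{1/2}/\det Q$, for two positive matrices $H$ and $Q$ of trace $n$. In rank one $H$ determines $Q$. No such relation is available in higher rank, and the Jacobian exceeds $1$ at any measure with $H=I$ and $Q\ne I$. We therefore move the barycenter by a small vector that depends quadratically on the measure. A Bochner type identity shows that this lowers the Jacobian, and for $q$ large the decrease outweighs the excess. This is done in Section~\ref{form}. Section~\ref{applications} contains applications, among them a degree theorem with the optimal constant.

\begin{cor}\label{degree}
Let $M$ be as in Theorem~\ref{main}, let $(Y,g)$ be a closed Riemannian $n$-manifold, and let $f:Y\to M$ be continuous. Then
\[h(g)^n\Vol(Y,g)\ge|\deg f|\,h(g_0)^n\Vol(M,g_0).\]
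If $\deg f\neq0$ and no $X_i$ is $\Hyp$, equality holds if and only if, after rescaling $g$, the map $f$ is homotopic to a Riemannian covering.
\end{cor}

\section{Calibration method}\label{method}

Except for Remark~\ref{planes}, this section adapts arguments of \cite{BCG2} and \cite{CF1}. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, and $\|\cdot\|$ for operator norms.

\subsection{The spherical volume}

Let $\partial X$ be the Furstenberg boundary of $X$, and $\nu_x$ the probability measure on it that is invariant under the stabilizer of $x$. Fix a basepoint $o$. Let $\cP=\cP(X)\subset L^1(\nu_o)$ be the set of probability measures equivalent to $\nu_o$. A tangent vector at $\mu$ is a measure $s\mu$, where $s$ lies in the space $L^2_0(\mu)$ of square integrable functions of mean zero. Its norm is the $L^2(\mu)$ norm of $s$. Taking square roots of densities identifies $\cP$, up to a factor $2$ on lengths, with the positive part of the unit sphere of $L^2(\nu_o)$. A map on $\cP$ is called smooth if it is locally the restriction of a smooth map on an open subset of $L^1(\nu_o)$.

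If $y\mapsto\mu_y$ is an equivariant family in $\cP$ indexed by $\widetilde Y$, we denote by $g_\mu$ the possibly degenerate metric that it induces on $Y$. Up to normalization, the spherical volume is the infimum of the volumes of such metrics. The entropy bounds it from above.

\begin{prop}\label{family}
Let $(Y,g)$ be a closed Riemannian $n$-manifold, $\rho$ an isometric action of $\pi_1Y$ on $X$, and $c>h(g)$. There is a $\rho$-equivariant $C^1$ map $\mu:\widetilde Y\to\cP$ such that
\[\tr_g g_\mu\le c^2\qquad\text{and}\qquad \mu_y\le e^{2c\,d(y,y')}\mu_{y'}.\]
In particular $\det_g g_\mu\le(c^2/n)^n$.
\end{prop}

\begin{proof}
Take $h(g)<c'<c$. Smoothing a distance function gives a smooth function $r$ on $\widetilde Y$ with $|r-c'd(y_0,\cdot)|\le1$ and $|dr|\le c$. The series
\[m_y=\sum_{\gamma\in\pi_1Y}e^{-r(\gamma^{-1}y)}\,\nu_{\rho(\gamma)o}\]
and its first derivative converge locally uniformly in $L^1(\nu_o)$. The derivative has the form $\tilde s\,m_y$, where $\tilde s(\theta)$ is a covector of norm at most $c$. Let $\mu_y$ be $m_y$ divided by its mass. Its derivative is $(\tilde s-\int\tilde s\,d\mu_y)\mu_y$, and both bounds follow.
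\end{proof}

\subsection{The barycenter}\label{barycenter}

In this paragraph $X$ is irreducible of dimension $n$, and carries any invariant metric, of entropy $h$. Put
\[P(x,\theta)=\frac{d\nu_x}{d\nu_o}(\theta),\qquad \xi=\nabla\log P,\qquad\sigma=\frac{h^2}{n},\]
so that $g_0$ is $\sigma$ times the given metric. We use the following standard facts (see \cite{Ebe,CF2}). Let $\fa_\theta\subset T_xX$ be tangent to the maximal flat asymptotic to the chamber $\theta$. Then $\xi\in\fa_\theta$ is the sum of the positive roots, with multiplicities, and $|\xi|=h$. The symmetric operator $-\nabla\xi$ vanishes on $\fa_\theta$. On the orthogonal complement, its eigenvalues are the numbers $\alpha(\xi)>0$, for $\alpha$ a positive root. Its trace is $h^2$. By irreducibility,
\begin{equation}\label{isotropy}
\int\xi\otimes\xi\,d\nu_x=-\int\nabla\xi\,d\nu_x=\sigma I .
\end{equation}

Let $\mu\in\cP$, and write $\E$ for integration against $\mu$. The function $-\E\log P(x,\cdot)$ has positive definite Hessian, by \eqref{isotropy} and because $\mu$ is equivalent to $\nu_x$. It is proper: along any ray, the slope of $-\log P(\cdot,\theta)$ has a positive limit for every $\theta$ opposite to a chamber containing the endpoint, hence for almost every $\theta$. Its minimum point is the \emph{barycenter} $\beta(\mu)$, characterized by $\E\xi=0$. The map $\beta$ is smooth by the implicit function theorem. At the point $\beta(\mu)$, set
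\[H=\sigma^{-1}\E(\xi\otimes\xi),\qquad Q=-\sigma^{-1}\E\nabla\xi .\]
Both are positive definite, of trace $n$. Differentiating $\E\xi=0$ gives
\begin{equation}\label{dbeta}
d\beta(s)=(\sigma Q)^{-1}\E(s\xi).
\end{equation}
For a smooth map $F:\cP\to X$, let $\Jac F=\det(dF\,dF^*)^{1/2}$, the adjoint being taken with respect to $g_0$. Then
\begin{equation}\label{jacbeta}
d\beta\,d\beta^*=Q^{-1}HQ^{-1},\qquad\Jac\beta=\frac{(\det H)^{1/2}}{\det Q}.
\end{equation}

\begin{defi}\label{retraction}
A \emph{calibrating map} is a smooth map $F:\cP\to X$, equivariant under all isometries, such that:
\begin{enumerate}
\item[(i)] $\Jac F\le1$;
\item[(ii)] along any sequence of measures with $\Jac F\to1$, we have $Q\to I$ and $dF\,dF^*\to I$;
\item[(iii)] $\|dF\|$ is bounded on the set where $Q\ge I/4$.
\end{enumerate}
\end{defi}

Equivariance forces $F(\nu_x)=x$. Suppose that $X$ has rank one and $n\ge3$. Then $Q$ is a linear function of $H$, and $\Jac\beta\le1-c|H-I|^2$ for some $c>0$. This inequality is \cite[Proposition B.5]{BCG2}, and is proved in \cite{Ruan} for the Cayley plane. Hence $\beta$ is a calibrating map in that case.

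\subsection{Calibration theory}

For $\Hyp$ we use the form $\omega$ of \cite[\S6]{BCG2}. Parametrize the circle by $\tau\in\R/2\pi\mathbb Z$ so that $\mu$ becomes uniform. Let $a_j,b_j$ be the coefficients of $s$ in the basis $\sqrt2\cos j\tau$, $\sqrt2\sin j\tau$, and $a'_j,b'_j$ those of $s'$. Then
\begin{equation}\label{omega}
\omega_\mu(s,s')=\sum_{j\ge1}\frac{a_jb_j'-b_ja_j'}{j}.
\end{equation}
Up to a constant, this is the integral of a primitive of $s\mu$ against $s'\mu$. So $\omega$ has constant coefficients in $L^1$, and is closed. It has comass $1$, it transforms under isometries like the area form, and its pullback by $x\mapsto\nu_x$ is the area form of $g_0$.

\begin{prop}\label{calibration}
Suppose that at most one factor of $X$ is $\Hyp$, and that each other factor has a calibrating map. Then the conclusions of Corollary~\ref{degree} hold for $M=\Gamma\backslash X$.
\end{prop}

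\begin{proof}
We have $\partial X=\prod\partial X_i$. Apply the calibrating maps $F_i$ to the marginals of $\mu$, using the same map on isometric factors. This defines a map $F$ from $\cP$ to the product $X'$ of the factors other than $\Hyp$. The differential of a marginal is a conditional expectation, whose adjoint is an isometric embedding. So the diagonal blocks of $dF\,dF^*$ are the $dF_i\,dF_i^*$, and Fischer's inequality gives $\Jac F\le\prod\Jac F_i\le1$.

Let $\Omega=F^*\mathrm{vol}_{X'}$ if there is no plane. Otherwise let $\Omega=\omega\wedge F^*\mathrm{vol}_{X'}$, with $\omega$ evaluated on the remaining marginal. In the second case, every $n$-dimensional subspace has an orthonormal basis with two vectors in $\ker dF$. So in both cases $\Omega$ has comass at most $1$. It is closed and $\Gamma$-invariant, and $x\mapsto\nu_x$ pulls it back to the volume form of $g_0$.

We may assume $f$ smooth. Take $\mu$ from Proposition~\ref{family}, with $\rho=f_*$. The affine homotopy from $\mu_y$ to $\nu_{\tilde f(y)}$ is equivariant and $C^1$. It pulls $\Omega$ back to a continuous, weakly closed form on $Y\times[0,1]$. By Stokes' theorem,
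\begin{equation}\label{stokes}
|\deg f|\Vol(M,g_0)=\Big|\int_Y\mu^*\Omega\Big|\le\Big(\frac{c}{\sqrt n}\Big)^n\Vol(Y,g).
\end{equation}
Letting $c\to h(g)$ proves the inequality.

Now assume that equality holds, that $\deg f\ne0$, and that there is no plane. Scale $g$ so that $h(g)=\sqrt n$. Then $\Vol Y=|\deg f|\Vol M$. Take $c_j\downarrow\sqrt n$, with families $\mu^j$. The maps $F\circ\mu^j$ descend to maps $f_j:Y\to M$ homotopic to $f$, and
\[|\det df_j|\le\Jac F\cdot(\det{}_g\,g_{\mu^j})^{1/2}\le(c_j/\sqrt n)^n,\qquad\int_Y|\det df_j|\ge\Vol Y.\]
After extraction, $|\det df_j|\to1$ almost everywhere. At such a point the trace bound forces $g_{\mu^j}\to g$. Moreover $\Jac F$ and all the $\Jac F_i$ tend to $1$. By (ii), the trace of $dF\,dF^*$ tends to $n$, so $dF\,dF^*\to I$. Hence $\limsup\|df_j\|\le1$ almost everywhere.

We claim that the $f_j$ are uniformly Lipschitz. Suppose that, on one factor, $Q(\mu)\ge I/2$ and $e^{-\eta}\mu\le\mu'\le e^\eta\mu$ with $\eta$ small. The third derivatives of $\log P$ are bounded, so the function defining $\beta(\mu')$ has Hessian at least $\sigma I/4$ on a ball of fixed radius about $\beta(\mu)$. Its gradient at the center is $O(\eta)$. For $\eta$ below a threshold depending only on $X$, its minimum therefore lies in this ball, and $Q(\mu')\ge I/4$. By (ii), the set of $y$ where $Q\ge I/2$ on all factors has a complement of volume tending to $0$. So this set becomes arbitrarily dense. The second bound of Proposition~\ref{family} then gives $Q\ge I/4$ everywhere for $j$ large, and the claim follows from (iii).

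A subsequence of $(f_j)$ thus converges uniformly to a map homotopic to $f$. Since $(\|df_j\|-1)_+\to0$ in $L^1$, the limit is $1$-Lipschitz. By \cite[Proposition C.1]{BCG2}, a $1$-Lipschitz map $Y\to M$ with $\Vol Y=|\deg|\Vol M$ is a Riemannian covering. The converse is clear.
\end{proof}

\begin{rmq}\label{planes}
In the proof of the inequality, $\omega$ could be replaced by any invariant calibration for $(\Hyp)^k$. The form of \cite[\S3.1]{Mer} (we refer to the arXiv version) does not provide one. Take $k=2$. When a cocycle is integrated against one probability measure and four measures of mass zero, the position of the probability measure only affects the sign. Placing it at the vertex shared by the two Euler cocycles shows that this form is a constant multiple of $\omega_1\wedge\omega_2$, where $\omega_i$ is \eqref{omega} on the $i$th marginal. For $0<\eps<1/2$, consider the density
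\[1+\eps\cos(\theta^2-2\theta^1)+\eps\cos(\theta^1-2\theta^2).\]
Its marginals are uniform, and $(s_1,\dots,s_4)=\sqrt2(\cos\theta^1,\sin\theta^1,\cos\theta^2,\sin\theta^2)$ is orthonormal. The conditional expectation of $e^{i\theta^2}$ given $\theta^1$ is $\frac\eps2e^{2i\theta^1}$, and symmetrically. Hence
\[(\omega_1\wedge\omega_2)(s_1,\dots,s_4)=1+\eps^4/64,\]
whereas the value on the tangent spaces of $x\mapsto\nu_x$ is $1$. The step that fails is the reduction to the uniform measure at the start of \cite[\S3.4]{Mer}, which does not preserve orthonormality. The example does not contradict the entropy inequality stated there.
\end{rmq}

\section{A calibrating form for $X_{p,q}$}\label{form}

Let $\KK$ be the real numbers, the complex numbers or the quaternions, and let $d=\dim_\R\KK$. For $q>p\ge2$, put
\[G=\mathrm U(p,q;\KK),\qquad K=K_1\times K_2=\mathrm U(p;\KK)\times\mathrm U(q;\KK),\qquad X=X_{p,q}=G/K.\]
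This space has rank $p$ and dimension $n=dpq$.

\begin{thm}\label{key}
There is an absolute constant $a_0$ such that $X_{p,q}$ has a calibrating map whenever $q\ge p^{a_0}$.
\end{thm}

Throughout this section, $C$ denotes a positive quantity, independent of $q$ and $\mu$, that is bounded by an absolute power of $p$. It may change from line to line. We assume that $q$ is larger than finitely many such quantities.

\subsection{Coordinates on the boundary}

Give the Lie algebra $\fk\oplus\fp$ of $G$ the norm $|T|^2=\frac12\operatorname{Re}\tr TT^*$. Identify $\fp$ with the space of $p\times q$ matrices through $U\mapsto\left(\begin{smallmatrix}0&U\\U^*&0\end{smallmatrix}\right)$, so that $\la U,U'\ra=\operatorname{Re}\tr UU'^*$. We work with this metric on $X$. Let $\fm$ be the space of $p\times p$ matrices, with the same scalar product. The group $K_1$ acts on $\fm$ by conjugation, and $K_2$ acts trivially. Tensor products are over $\R$.

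A point $\theta\in\partial X$ is a complete flag of isotropic subspaces of $\KK^p\oplus\KK^q$. The largest one is a graph $\{(z,W^*z)\}$, where $W\in\fp$ and $WW^*=I$. Projecting the flag to $\KK^p$ gives a point of the manifold $\Fl$ of complete flags of $\KK^p$. This point and $W$ determine $\theta$.

The positive roots are $\epsilon_i\pm\epsilon_j$ $(i<j)$, $\epsilon_i$ and $2\epsilon_i$, with multiplicities $d$, $d(q-p)$ and $d-1$. Adding them up gives
\[\xi=(\kappa+A)W,\qquad\kappa=d(q+1)-2.\]
Here $A:\Fl\to\fm$ is the Hermitian matrix with eigenvalue $d(p+1-2i)$ on the $i$th line of the orthogonal splitting of the flag. It does not depend on $q$, and its $\nu_o$-mean is zero. We have $h^2=p\kappa^2+|A|^2$ and $|\sigma-\kappa|\le C$. Also $\alpha(\xi)\ge1$ for every positive root $\alpha$.

An \emph{observable} is a $K$-equivariant map $\psi:\partial X\to V$, where $V$ is a $K$-module built from an absolutely bounded number of copies of $\fp$ and $\fm$ by sums, tensor products and submodules. Its norm $|\psi|$ is constant on $\partial X$. It extends $G$-equivariantly to a family $\psi(x,\theta)$ of sections of $G\times_KV$. The covariant derivative in $x$ is again an observable, given by
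\[\nabla_U\psi(\theta)=\frac{d}{dt}\Big|_{t=0}\psi(e^{-tU}\theta).\]
We use the same formula for arbitrary functions on $\partial X$, and we set
\[D\psi=\nabla\psi+\xi\otimes\psi .\]
By the Iwasawa decomposition, $U$ has the same velocity at $\theta$ as some $T\in\fk$ with $|T|\le|U|$. So an observable satisfies $|\nabla_U\psi|\le C|U||\psi|$, whence
\begin{equation}\label{size}
|\nabla\psi|\le C\sqrt q\,|\psi|,\qquad|D\psi|\le Cq\,|\psi| .
\end{equation}
Means of observables are always taken at $\beta(\mu)$, which we may move to $o$.

To first order, $e^{-tU}$ sends $(z,W^*z)$ to $(z-tUW^*z,\;W^*z-tU^*z)$. So the flag in $\KK^p$ is moved by the matrix $-UW^*$, and
\[\nabla_UW=WU^*W-U.\]
To record the consequences, let $\fm\otimes\fm$ act on $\fp\otimes\fp$ by $(B\otimes B')\cdot(U\otimes U')=BU\otimes B'U'$. Put $w=W\otimes W$, and let $\ell(B)\in\fp\otimes\fp$ be the form $\la BU,U'\ra$. Since $\la BW,U\ra=\la B,UW^*\ra$, every bilinear function of $(UW^*,U'W^*)$ has the form $\Phi\cdot w$. Hence, for smooth $\chi:\Fl\to\R$ and $S:\Fl\to\fm$,
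\begin{equation}\label{rules}
\nabla\chi=(\partial\chi)W,\qquad\nabla(SW)=-\ell(S)+(\cR S)\cdot w .
\end{equation}
Here $\partial$ and $\cR$ are $K_1$-equivariant first order differential operators on $\Fl$, with values in $\fm$ and $\fm\otimes\fm$. They are \emph{independent of $q$}, and their coefficients are bounded by $C$. The tensor $\Theta=\cR(I)$ is constant, and $\Theta\cdot w$ is the form $\la WU^*W,U'\ra$.

\subsection{A relation between $H$ and $Q$}

The next lemma bounds $Q-I$ by $H-I$, up to an error that is governed by one observable on $\Fl$. From now on,
\[t=|H-I|.\]
Let $V_0$ be the orthogonal complement of the $\fk_1$-invariant vectors in $\fm\oplus(\fm\otimes\fm)$.

\begin{lem}\label{compare}
There is an observable $\psi:\Fl\to V_0$ with $|\psi|\le C$ and the following property. For $\mu\in\cP$, set
\[u_j=\E D^j\psi,\qquad N=|u_0|^2+q^{-1}|u_1|^2+q^{-3}|u_2|^2 .\]
Then
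\begin{align}
|Q-I|&\le0.51\,t+Cq^{-3/2}\sqrt N,\label{fine}\\
|Q-I|&\le C\,(q^{-1/2}+t/q).\label{crude}
\end{align}
\end{lem}

\begin{proof}
By \eqref{rules},
\[\xi\otimes\xi=\big((\kappa+A)\otimes(\kappa+A)\big)\cdot w,\qquad-\nabla\xi=\ell(\kappa+A)-(\kappa\Theta+\cR A)\cdot w .\]
Let $\pi$ be the orthogonal projection of $\fp\otimes\fp$ onto its $K_2$-invariant part, which is $\ell(\fm)$, and let $\pi'=1-\pi$. Both commute with the action of $\fm\otimes\fm$. We have $|\ell(B)|^2=dq|B|^2$ and $\pi(U\otimes U')=\ell(U'U^*)/(dq)$.

\emph{The invariant part.} Since $WW^*=I$ and $dq\sigma=\kappa^2+|A|^2/p$,
\[\pi(\xi\otimes\xi/\sigma)=\ell\big(I+2A/\kappa+q^{-2}\varphi_1\big),\qquad\pi(-\nabla\xi/\sigma)=\ell\big(I+A/\kappa+q^{-2}\varphi_2\big).\]
Here $\varphi_1,\varphi_2:\Fl\to\fm$ are observables of $\nu_o$-mean zero and norm at most $C$. The constant terms are identified by \eqref{isotropy}. With $\varphi=\varphi_2-\varphi_1/2$, we get
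\begin{equation}\label{inv}
\pi(Q-I)=\tfrac12\pi(H-I)+q^{-2}\ell(\E\varphi),\qquad|\pi(Q-I)|\le Cq^{-1/2}.
\end{equation}

\emph{The remaining part.} The observable
\[\Phi_0=\Theta\,(A\otimes I+I\otimes A+\kappa^{-1}A\otimes A)-\cR A\]
has norm at most $C$, and
\begin{equation}\label{noninv}
\pi'Q=-\kappa^{-1}\Theta\cdot\pi'H+\sigma^{-1}\pi'\,\E(\Phi_0\cdot w).
\end{equation}
Since $\pi'I=0$, \eqref{inv} and \eqref{noninv} prove \eqref{crude}.

We now express the last term through a second derivative. For $\chi:\Fl\to\R$ we have $D\chi=SW$, where $S=\chi(\kappa+A)+\partial\chi$. Hence
\[D^2\chi=-\ell(S)+\big(\cR S+(\kappa+A)\otimes S\big)\cdot w .\]
The coefficient of $w$ is a polynomial in $\kappa$ with leading term $\kappa^2\chi\,I\otimes I$. Let
\[m:(\fp\otimes\fp)\otimes(\fm\otimes\fm)\to\fp\otimes\fp\]
be the action map, so that $\|m\|\le C$. Applying the last formula to the components of an observable $\Phi:\Fl\to\fm\otimes\fm$ gives
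\[\pi'm(D^2\Phi)=\pi'\big((\kappa^2\Phi+\kappa R_1\Phi+R_0\Phi)\cdot w\big).\]
The operators $R_0,R_1$ are $K_1$-equivariant, of order at most two, and independent of $q$. They therefore preserve the finite dimensional space of observables $\Fl\to\fm\otimes\fm$. They have norm at most $C$ on that space, because the derivatives of an equivariant map are given by the action of $\fk_1$. As $q$ is large, there is a unique observable $\Phi$ with
\[\Phi+\kappa^{-1}R_1\Phi+\kappa^{-2}R_0\Phi=\Phi_0,\]
and $|\Phi|\le C$.

Let $\bar\Phi$ be the $\nu_o$-mean of $\Phi$, and put $\psi=(\varphi,\Phi-\bar\Phi)$. The identity component of $K_1$ is transitive on $\Fl$. So the $\fk_1$-invariant component of $\psi$ is constant, hence zero, and $\psi$ takes values in $V_0$. Since $\E D^2\bar\Phi=\sigma(H-Q)\otimes\bar\Phi$, the last term of \eqref{noninv} has norm at most $Cq^{-3}|u_2|+Cq^{-2}|H-Q|$. Together with \eqref{inv}, this gives
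\[|Q-I|\le\big(\tfrac12+C/q\big)t+Cq^{-3/2}|u_0|+Cq^{-3}|u_2|+Cq^{-2}|Q-I|,\]
and \eqref{fine} follows.
\end{proof}

\subsection{Definition of the form}

Put
\[\Psi=(\psi,\;q^{-1}D\psi,\;q^{-2}D^2\psi),\qquad v=\E\Psi=(u_0,\;q^{-1}u_1,\;q^{-2}u_2).\]
By \eqref{size}, $|\Psi|\le C$ and $|v|^2\le N\le Cq$. Let $(e_b)$ be an orthonormal basis of $\fp$. For a $K$-equivariant quadratic map $v\mapsto Z(v)\in\fp$, define
\[\delta Z=\sum_b\big\la dZ_v(\E D_{e_b}\Psi),\,e_b\big\ra .\]
This is the divergence at $o$ of the vector field $x\mapsto Z\big(\int\Psi(x,\theta)P(x,\theta)\,d\mu(\theta)\big)$. The following lemma is the heart of the proof. It combines the Bochner formula with a version weighted by curvature, in the manner of Matsushima's vanishing theorem \cite{Mat}.

\begin{lem}\label{bochner}
There is a $K$-equivariant quadratic map $Z$ with $\|dZ_v\|\le C|v|$, such that $\delta Z\ge N$ for every $\mu\in\cP$.
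\end{lem}

\begin{proof}
The operators $D_U$ are the infinitesimal action of $\fp$ on densities on $\partial X$. In this representation $T\in\fk$ acts on an observable $\phi$ by $D_T\phi=-T\phi$. It is a principal series representation, so the Casimir element of $G$ acts by a scalar. The scalar is zero, because total mass is an invariant functional. Therefore
\begin{equation}\label{casimir}
[D_U,D_{U'}]\phi=-[U,U']\phi,\qquad\sum_bD_{e_b}^2\phi=-\cC\phi,
\end{equation}
where $\cC=-\sum T^2$, the sum running over an orthonormal basis of $\fk$.

On $V_0$ only $\fk_1$ acts, and it has no invariant vector. Weights being integral, $C^{-1}\le\cC\le C$ on $V_0$. On $\fp\otimes V_0$ we have $0\le\cC\le Cq$. Let $(T_i)$ be an orthonormal basis of $\fk_1$, and set
\begin{gather*}
Z_0=\sum_b\la u_0,u_1(e_b)\ra e_b,\qquad Z_1=\sum_b\la u_1,u_2(e_b,\cdot)\ra e_b,\\
Z_*=\sum_{i,b}\la T_iu_0,u_1(T_ie_b)\ra e_b .
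\end{gather*}
Applying \eqref{casimir} to $\psi$ and $D\psi$ gives
\[\delta Z_0=|u_1|^2-\la\cC u_0,u_0\ra,\qquad\delta Z_1=|u_2|^2-\la\cC u_1,u_1\ra\ge|u_2|^2-Cq|u_1|^2 .\]
The $\fk_1$-component of $[U,U']$ is $UU'^*-U'U^*$, and $\sum_be_be_b^*=dq\,I$. So for $T\in\fk_1$, the $\fk_1$-component of $\sum_b[e_b,Te_b]$ is $-2dq\,T$. Since $T$ is skew-symmetric on $\fp$,
\[\sum_bD_{e_b}D_{Te_b}\psi=\frac12\sum_b[D_{e_b},D_{Te_b}]\psi=dq\,T\psi .\]
Consequently, for some $c_0\le C$,
\[\delta Z_*=\sum_{i,b}\la T_i(u_1(e_b)),u_1(T_ie_b)\ra+dq\sum_i|T_iu_0|^2\ge dq\la\cC u_0,u_0\ra-c_0|u_1|^2 .\]
The factor $q$ in this line is what allows a positive combination. Take $c_1=2\|(\cC|_{V_0})^{-1}\|$, $c_2=c_0c_1+2$, and
\[Z=q^{-1}(c_1Z_*+c_2Z_0)+q^{-3}Z_1 .\]
Then
\[\delta Z\ge(dc_1-c_2/q)\la\cC u_0,u_0\ra+q^{-1}(2-C/q)|u_1|^2+q^{-3}|u_2|^2\ge N .\]
When $Z$ is written in terms of $v$, the powers of $q$ cancel. The Cauchy--Schwarz inequality then gives $\|dZ_v\|\le C|v|$.
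\end{proof}

Let $\eps=1/100$. Fix a smooth function $\eta:\R_+\to[0,1]$ equal to $1$ on $[0,\eps]$ and to $0$ on $[2\eps,\infty)$. We define
\begin{equation}\label{defF}
F(\mu)=\exp_{\beta(\mu)}\zeta,\qquad\zeta=-q^{-2}\,\eta(t)\,Z(v).
\end{equation}
The calibrating form will be $F^*\mathrm{vol}_{g_0}$. The map $F$ is smooth and $G$-equivariant. When $\KK=\mathbb C$, every step of the construction also commutes with complex conjugation. So $F$ is equivariant under all isometries of $X$. The idea of absorbing a small excess of Jacobian by a quadratic perturbation of a projection appears in the work of Burago and Ivanov \cite{BI} on filling volumes, with a different perturbation.

\subsection{The calibrating inequality}

Since $H$ and $Q$ have trace $n$, formula \eqref{jacbeta} can be written
\begin{equation}\label{logjac}
\log\Jac\beta=-\tfrac12\tr\gamma(H)+\tr\gamma(Q),\qquad\gamma(x)=x-1-\log x\ge0 .
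\end{equation}
We begin with the region $t\ge2\eps$, where $F$ and $\beta$ agree to first order. In the last case of the proof, small eigenvalues of $Q$ are matched with small eigenvalues of $H$, following the idea of \cite{CF2}.

\begin{lem}\label{far}
If $t\ge2\eps$, then $\log\Jac\beta\le-\eps^2/2$.
\end{lem}

\begin{proof}
From $\gamma(x)\ge(x-1)^2/(2\max(1,x))$ we get
\[\tfrac12\tr\gamma(H)\ge\frac{t^2}{4(1+t)}.\]
We also have $\gamma(x)\le(x-1)^2$ for $x\ge1/2$. If $t\le\sqrt q$, then \eqref{crude} gives $\tr\gamma(Q)\le C/q$, and the lemma follows.

Let $t\ge\sqrt q$, and let $\lambda\le1$ be the least eigenvalue of $Q$. As $t\le n$, \eqref{crude} gives $|Q-I|\le C$. So at most $C$ eigenvalues of $Q$ are below $1/2$, and
\[\tr\gamma(Q)\le C+C\log(1/\lambda).\]
If $\lambda\ge q^{-4}$, then $\log\Jac\beta\le-\sqrt q/8+C\log q\le-1$.

Suppose that $\lambda<q^{-4}$, and let $U$ be a unit eigenvector for $\lambda$. Since $\alpha(\xi)\ge1$ for all positive roots, $\E\dist(U,\fa_\theta)^2\le\sigma\lambda$. The elements of $\fa_\theta$ are the $BW$ with $B$ Hermitian and commuting with $A$. For these, $(BW)^*\xi$ is Hermitian. Hence
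\[|U^*\xi-\xi^*U|\le2h\dist(U,\fa_\theta).\]
Choose unit vectors $e\in\KK^p$ and $e'\in\KK^q$ with $Ue'=re$ and $r\ge p^{-1/2}$. For a unit vector $z\in\ker U$,
\[r\,\la\xi,ez^*\ra=\operatorname{Re}\,e'^*(U^*\xi-\xi^*U)z .\]
So the quadratic form $H$ is at most $4ph^2\lambda\le C\lambda^{1/2}\le\lambda^{1/4}$ on the subspace $\{ez^*:z\in\ker U\}$. Thus $H$ has at least $q-p$ eigenvalues not exceeding $\lambda^{1/4}$, and
\[\log\Jac\beta\le-\frac{q-p}{2}\Big(\frac14\log\frac1\lambda-1\Big)+C+C\log\frac1\lambda\le-1 .\qedhere\]
\end{proof}

\begin{lem}\label{near}
If $t\le\eps$, then
\[\log\Jac F\le-\frac{t^2}{20}-\frac{N}{2q^2}.\]
If $\eps\le t\le2\eps$, then $\log\Jac F\le-\eps^2/20$.
\end{lem}

\begin{proof}
Assume $t\le2\eps$. By \eqref{fine} and $N\le Cq$, all eigenvalues of $H$ and $Q$ are within $1/50$ of $1$. In that range $0.49(x-1)^2\le\gamma(x)\le0.51(x-1)^2$. Moreover \eqref{fine} gives $|Q-I|^2\le0.3\,t^2+Cq^{-3}N$. By \eqref{logjac},
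\begin{equation}\label{excess}
\log\Jac\beta\le-0.09\,t^2+Cq^{-3}N .
\end{equation}

\emph{Derivatives of means.} Define $J:\fp\to L^2_0(\mu)$ by $JU=\la\xi,U\ra$. Adjoints now refer to the metric of $\fp$. We have $J^*J=\sigma H$, and $L:=d\beta=(\sigma Q)^{-1}J^*$ by \eqref{dbeta}. The right inverse $L^+=L^*(LL^*)^{-1}$ equals $JH^{-1}Q$. Thus
\[\|L\|\le Cq^{-1/2},\qquad\|J\|+\|L^+\|\le C\sqrt q,\qquad|L^+|\le Cq .\]
A prime will denote the covariant differential, along $\beta$, of a function of $\mu$. For an observable $\phi$,
\begin{equation}\label{dmean}
(\E\phi)'(s)=\E(s\phi)+\E\nabla_{Ls}\phi .
\end{equation}
By Bessel's inequality, $s\mapsto\E(s\phi)$ has Hilbert--Schmidt norm at most $|\phi|$. With \eqref{size}, this gives
\[|(\E\phi)'|\le C|\phi|,\qquad|\E(\xi\otimes\phi)|\le C\sqrt q\,|\phi| .\]
Apply this to $\Psi$, and to $\xi\otimes\xi/\sigma$, whose norm is $n$. We find
\begin{equation}\label{bounds}
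|Z|+|Z'|\le C|v|\le C\min(1,\sqrt N),\qquad|\eta(t)'|\le Cq .
\end{equation}
In particular $|\zeta|\le Cq^{-2}$ and $|\zeta'|\le C/q$.

\emph{Effect of the perturbation.} Let $r$ be the nonnegative square root of $(\operatorname{ad}\zeta)^2$ on $\fp$, so that $\|r\|\le2|\zeta|$. Up to parallel transport, the Jacobi equation gives
\[dF=\cosh r\circ(L+\Lambda),\qquad\Lambda=\frac{\tanh r}{r}\circ\zeta' .\]
We have $\log\det\cosh r\le2n|\zeta|^2$, $|\Lambda|\le|\zeta'|$ and $|\Lambda-\zeta'|\le C|\zeta|^2$. Apply $\log\det B\le\tr(B-I)$ to
\[B=(LL^*)^{-1/2}(L+\Lambda)(L+\Lambda)^*(LL^*)^{-1/2}.\]
This gives $\frac12\log\det B\le\tr(\Lambda L^+)+\frac12\|L^+\|^2|\Lambda|^2$. Therefore
\begin{equation}\label{perturb}
\log\Jac F\le\log\Jac\beta+\tr(\zeta'L^+)+Cq\,(|\zeta|^2+|\zeta'|^2).
\end{equation}

\emph{The case $\eps\le t\le2\eps$.} By \eqref{bounds}, $\zeta'$ is the sum of an operator of Hilbert--Schmidt norm at most $Cq^{-2}$ and an operator of rank at most one and norm at most $C/q$. So $|\tr(\zeta'L^+)|\le Cq^{-1/2}$. Now \eqref{excess} and \eqref{perturb} give
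\[\log\Jac F\le-0.09\,\eps^2+Cq^{-1/2}\le-\eps^2/20.\]

\emph{The case $t\le\eps$.} Here $\zeta'=-q^{-2}Z'$. By \eqref{dmean},
\[v'(L^+U)=\E D_U\Psi+\E\big(\la\xi,(H^{-1}Q-I)U\ra\,\Psi\big).\]
Compose with $dZ_v$ and take the trace. Lemma~\ref{bochner} and \eqref{fine} give
\[\tr(Z'L^+)\ge\delta Z-C\sqrt{qN}\,|H^{-1}Q-I|\ge N-C\sqrt{qN}\,t-CN/q .\]
By \eqref{bounds}, the last term of \eqref{perturb} is at most $Cq^{-3}N$. With \eqref{excess}, we obtain
\[\log\Jac F\le-0.09\,t^2-q^{-2}N+Cq^{-3/2}\sqrt N\,t+Cq^{-3}N .\]
The mixed term is at most $0.04\,t^2+Cq^{-3}N$. For $q$ large, the terms $Cq^{-3}N$ add up to at most $q^{-2}N/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
We check Definition~\ref{retraction} for the map \eqref{defF}. Lemmas~\ref{far} and~\ref{near} give (i). They also show that $\Jac F\to1$ forces $t\to0$ and $N\to0$. Then $Q\to I$ by \eqref{fine}, and $\zeta,\zeta'\to0$ by \eqref{bounds}. So (ii) follows from \eqref{jacbeta}. Finally, $dF$ is bounded on $\{t\le2\eps\}$ by the proof of Lemma~\ref{near}, and equals $d\beta$ elsewhere. So (iii) also follows from \eqref{jacbeta}.
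\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $a=\max(6,a_0+3)$. By Cartan's classification \cite[Chapter X]{Hel}, an irreducible space of rank $p\ge2$ that is not one of the $X_{p,q}$ has dimension at most $8p^2<p^a$. So each factor of higher rank is some $X_{p,q}$ with $dpq\ge p^a$, and then $q\ge p^{a-3}\ge p^{a_0}$. By Theorem~\ref{key} and paragraph~\ref{barycenter}, every factor other than $\Hyp$ has a calibrating map. Apply Proposition~\ref{calibration} to the identity of $M$.
\end{proof}

\section{Applications}\label{applications}

\begin{proof}[Proof of Corollary~\ref{degree}]
We have just verified the hypothesis of Proposition~\ref{calibration}, and that proposition allows any $Y$ and $f$.
\end{proof}

Discreteness of $\Gamma$ plays no role in \eqref{stokes}. We can therefore extend the Milnor--Wood type inequality of \cite{BCG3} to our spaces. Let $\rho$ be an action of $\pi_1Y$ on $X$ by orientation preserving isometries. Its volume $\Vol(\rho)$ is the integral over $Y$ of the pullback of $\mathrm{vol}_{g_0}$ by any smooth equivariant map $\widetilde Y\to X$.

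\begin{cor}
Let $X$ be as in Theorem~\ref{main}, and let $(Y,g)$ be a closed Riemannian $n$-manifold. Then every such $\rho$ satisfies
\[|\Vol(\rho)|\le\Big(\frac{h(g)}{h(g_0)}\Big)^n\Vol(Y,g).\]
\end{cor}

\begin{proof}
Proposition~\ref{family} applies to $\rho$. The homotopy used for \eqref{stokes} gives $\int_Y\mu^*\Omega=\Vol(\rho)$.
\end{proof}

As in \cite[\S9]{BCG2} and \cite[\S4]{Mer}, the entropy inequality also gives an explicit bound on the minimal volume, the infimum of $\Vol(M,g)$ over metrics with sectional curvature in $[-1,1]$. We do not claim that this bound is optimal.

\begin{cor}
If $M$ is as in Theorem~\ref{main}, then
\[\MinVol(M)\ge\Big(\frac{\sqrt n}{n-1}\Big)^n\Vol(M,g_0).\]
\end{cor}

\begin{proof}
By Bishop's comparison theorem, such metrics have $h(g)\le n-1$.
\end{proof}

\end{document}
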